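# Extremal eigenvalues of the white noise Anderson Hamiltonian in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions two and three, the largest eigenvalues of the Anderson Hamiltonian with white noise potential on a large cube are known to first order. Here we determine their fluctuations. The normalized eigenvalues converge to a Poisson point process with exponential intensity, so the largest one is asymptotically Gumbel. The eigenfunctions localize at independent uniform points, around which both the eigenfunction and the noise take deterministic shapes. This settles a conjecture of Hsu and Labbé.

*Keywords:* Anderson Hamiltonian, extreme value theory, localization, Poisson statistics, white noise

## 1. Introduction

The edge of the spectrum of a random Schrödinger operator governs low-energy localization and the long-time behavior of diffusion in a random medium; see the monographs of Carmona and Lacroix [8] and König [16]. Its study is an extreme value problem, since the extremal eigenvalues are produced by a few exceptional peaks of the potential.

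Consider the operator $\Delta+\xi$ on the cube $(0,L)^d$, where $\xi$ is Gaussian white noise. For $d=1$, McKean [24] proved that its largest eigenvalue $\Lambda_1$ satisfies

$$\lim_{L\to\infty}\mathbb P\big(4\sqrt{a_L}\,(\Lambda_1-a_L)\le x\big)=\exp(-e^{-x}),\qquad x\in\mathbb R,$$

for suitable constants $a_L$. Dumaz and Labbé [11] obtained the Poisson limit of the extremal eigenvalues and the shape of the eigenfunctions. These proofs rest on the Riccati transform, which is specific to one dimension. On the lattice, Poisson limits are known in every dimension for several classes of potentials; see Biskup and König [2] and Cannizzaro, Labbé and van Zuijlen [6].

For $d=2,3$ the operator exists only after renormalization. It was constructed by Allez and Chouk [1], Gubinelli, Ugurcan and Zachhuber [13], Labbé [18] and Matsuda and van Zuijlen [23]. Chouk and van Zuijlen [9] for $d=2$, and Hsu and Labbé [15] for $d\le3$, showed that the largest eigenvalues grow like an explicit multiple of $(\ln L)^{2/(4-d)}$. Logarithmic asymptotics for the integrated density of states are given in [22, 23]. Hsu and Labbé [15] conjectured that the full one-dimensional picture persists: Poisson statistics, uniform localization centers, and shapes given by the optimizer of the Gagliardo–Nirenberg inequality. To our knowledge, even the order of the fluctuations was open for $d=2,3$.

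We prove this conjecture using an idea of Das, Engelke and Hashorva [10]. To treat maxima of non-Gaussian processes, they write each process locally as

$$X+\phi\,W(t)-t/2+\delta(t).$$

Here $X$ is the normalized value at a reference time, $W$ is a Brownian motion and $\delta$ is negligible. The factor $\phi$ is random, but it is close to one when $X$ is extreme. Starting from an exponential tail for $X$, they deduce convergence to the process of Brown and Resnick [5].

We show that a high eigenvalue has the same decomposition when the noise is slightly resampled, with $\phi$ essentially a multiple of the squared $L^4$ norm of the eigenfunction. We then argue in the opposite direction: the resampling is reversible, and this forces the tail of $X$ to be exponential.

Section 2 introduces the operator and states the results. Section 3 contains the main lemma and the proofs, and Section 4 discusses what remains open. The results quoted from the literature and a regularity estimate are collected in the Appendix.

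## 2. Extremal behavior of eigenvalues and eigenfunctions

Throughout, $d\in\{2,3\}$. Cubes are open and parallel to the axes, and $D_L=(0,L)^d$. Let $\xi$ be white noise on $\mathbb R^d$, and let $\xi_\varepsilon$ be its convolution with a smooth, even, compactly supported mollifier at scale $\varepsilon$.

There are constants $c_\varepsilon$ such that, for every cube $B$, the Dirichlet operators $\Delta+\xi_\varepsilon-c_\varepsilon$ on $L^2(B)$ converge in probability, in the norm resolvent sense, to a self-adjoint operator $\mathcal H_B$ with compact resolvent [18, 23]. We denote its eigenvalues by $\Lambda_1(B)\ge\Lambda_2(B)\ge\cdots$, and the number of those exceeding $a$ by $\mathcal N_B(a)$. The convention $-\Delta+\xi$ of [15] is obtained by changing the signs of the operator and of the noise.

Let $Q$ be the unique positive radial solution in $H^1(\mathbb R^d)$ of $\Delta Q+Q^3=Q$, and put

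$$\psi=\frac{Q}{\|Q\|_2},\qquad \rho=\frac12\|Q\|_4^4,\qquad s(a)=\frac{a^{d/2-1}}{\|Q\|_2^2}.$$

The Pohozaev identity $\|Q\|_2^2=(1-d/4)\|Q\|_4^4$ gives

$$\frac{d}{da}\big(\rho a^{2-d/2}\big)=\frac1{s(a)}.\tag{1}$$

Define the tail $T_R(a)=\mathbb P(\Lambda_1(D_R)>a)$ and the normalizing constants

$$a_L=\inf\{a:T_1(a)\le L^{-d}\},\qquad s_L=s(a_L).$$

Then $a_L\sim(d\rho^{-1}\ln L)^{2/(4-d)}$ by Lemma 3.2 below. Thus $s_L$ is constant for $d=2$ and of order $\ln L$ for $d=3$. Set

$$X_{k,L}=\frac{\Lambda_k(D_L)-a_L}{s_L},$$

and let $X_1>X_2>\cdots$ be the points of a Poisson process on $\mathbb R$ with intensity $e^{-x}dx$.

**Theorem 2.1.** *For every $n$, as $L\to\infty$,*

$$(X_{1,L},\dots,X_{n,L})\xrightarrow{d}(X_1,\dots,X_n).$$

*In particular, $\mathbb P(\Lambda_1(D_L)\le a_L+xs_L)\to\exp(-e^{-x})$ for all $x\in\mathbb R$.*

Next, let $\varphi_{k,L}$ be real orthonormal eigenfunctions of $\mathcal H_{D_L}$, extended by zero to $\mathbb R^d$. Let $U_{k,L}$ be a point at which $|\varphi_{k,L}|$ is maximal, and choose the sign so that $\varphi_{k,L}(U_{k,L})>0$.

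**Theorem 2.2.** *As $L\to\infty$, the following statements hold.*

1. *For every $n$, $(X_{k,L},U_{k,L}/L)_{k\le n}\xrightarrow{d}(X_k,U_k)_{k\le n}$, where the $U_k$ are uniform on $(0,1)^d$, independent of each other and of $(X_k)$.*
2. *For every $k$, in probability, both in $L^2(\mathbb R^d)$ and uniformly,*
$$a_L^{-d/4}\varphi_{k,L}\big(U_{k,L}+\cdot/\sqrt{a_L}\big)\to\psi .$$
3. *For every $k$, in probability, when tested against any function in $C_c^\infty(\mathbb R^d)$,*
$$a_L^{-1}\xi\big(U_{k,L}+\cdot/\sqrt{a_L}\big)\to Q^2 .$$

The centering can also be expressed through the integrated density of states $N(a)=\lim_{L\to\infty}L^{-d}\,\mathbb E\,\mathcal N_{D_L}(a)$, whose existence is shown in [23].

**Corollary 2.3.** *As $a\to\infty$, we have $N(a)\sim T_1(a)$, and $N(a+xs(a))\sim e^{-x}N(a)$ for every $x\in\mathbb R$.*

## 3. Proofs

Large deviation theory determines $T_R(a)$ only up to a factor $\exp(o(a^{2-d/2}))$, which is too coarse to detect fluctuations. We therefore compare the tail at nearby levels without computing it. The following main lemma is the result of this comparison.

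**Lemma 3.1.** *For all $R>0$ and $x\in\mathbb R$,*

$$\lim_{a\to\infty}\frac{T_R(a+xs(a))}{T_1(a)}=R^de^{-x}.$$

We begin with some notation. Fix a cube $B$ of side $R$, write $\Lambda_k=\Lambda_k(B)$, and let $\varphi$ be a normalized principal eigenfunction, extended by zero. For a level $a$ and a point $y$, put $s=s(a)$ and

$$r=\|Q\|_4^2\,a^{1-d/4},\qquad V_{a,y}=aQ^2\big(\sqrt a(\cdot-y)\big),\qquad \psi_{a,y}=a^{d/4}\psi\big(\sqrt a(\cdot-y)\big).$$

Then

$$r^2/2=\rho a^{2-d/2},\qquad \|V_{a,y}\|_2=r,\qquad \psi_{a,y}^2=sV_{a,y},\qquad sr^2\asymp a .$$

Divide $B$ into $\lceil a^{11/20}\rceil^d$ equal cells. Let $P$ be the orthogonal projection of $L^2(\mathbb R^d)$ onto the span of their indicators. We define $P\xi$ as the almost sure limit of $P\xi_\varepsilon$ along a fast sequence, so that $P(\xi+h)=P\xi+Ph$ for all $h\in L^2$. The values of $P\xi$ are Gaussian with standard deviation of order $a^{11d/40}$. Hence, with probability tending to one,

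$$\|P\xi\|_\infty\le a^{d/4+1/10}.\tag{2}$$

Let $W,F$ and $\Omega_0$ be as in Lemma A.1. Choose a compact set of noises $\mathcal K\subset\Omega_0$, of probability at least $3/4$, with two properties:

- $(W,F)$ stays in a compact set of continuous functions on $\bar B$;
- $\xi$ stays bounded in the Hölder–Besov space $C^{-d/2-1/4}$ on a neighborhood of $\bar B$.

For large $a$, choose a compact $\mathcal K_a\subset\mathcal K$, of probability at least $1/2$, on which (2) holds.

Let $\gamma$ be the constant of Lemma A.2. We call $\xi$ *$(\eta,a)$-regular in $B$* if $\xi=\xi_0+h$ with $\xi_0\in\mathcal K_a$, and if for some $y\in B$ and a suitable sign of $\varphi$,

$$\|h-V_{a,y}\|_2\le\eta r,\quad \|\varphi-\psi_{a,y}\|_2\le\eta,\quad \|\varphi^2-\psi_{a,y}^2\|_2\le\eta sr,\quad \Lambda_2\le(1-\gamma)a.\tag{3}$$

The next lemma says that high eigenvalues come from regular noises. Part (a) is known [9, 15], and we include it because it follows from the same estimate. Deriving large deviations from Gaussian isoperimetry is a classical method; see Ledoux [20].

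**Lemma 3.2.** *(a) As $a\to\infty$, $T_R(a)=\exp(-(1+o(1))r^2/2)$.*

*(b) For every $\eta>0$ there is $\kappa\in(0,\gamma)$ such that the following holds for all large $a$. Outside an event of probability at most*

$$\beta_a=\exp\big(-(1+\kappa)r^2/2\big),$$

*the inequality $\Lambda_1>(1-\kappa)a$ implies that $\xi$ is $(\eta,a)$-regular.*

*Proof.* Write $\|w\|_a^2=\|\nabla w\|_2^2+a\|w\|_2^2$. After scaling, the Sobolev inequality of Lemma A.2 reads

$$r\|w\|_4^2\le\|w\|_a^2.\tag{4}$$

Let $\xi_0\in\mathcal K$ and $\|h\|_2\le2r$. Let $W,F$ and the form $\mathcal E$ be those of $\xi_0$. All error terms below are uniform in $\xi_0$ and $h$.

By compactness there is a smooth $\widetilde W$ with $\|W-\widetilde W\|_\infty=o(1)$ and $\|\nabla\widetilde W\|_\infty=o(\sqrt a)$. For $u=e^Wv$ with $v\in H_0^1(B)$, put $\tilde u=e^{\widetilde W}v$. The map $u\mapsto\tilde u$ is a bijection from the form domain onto $H^1_0(B)$.

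Since $e^{\widetilde W}\nabla v=\nabla\tilde u-\tilde u\nabla\widetilde W$, we have

$$\int e^{2W}|\nabla v|^2=\|\nabla\tilde u\|_2^2+o(\|\tilde u\|_a^2),\qquad \Big|\int F\cdot\nabla(v^2)\Big|\le Ca^{-1/2}\|\tilde u\|_a^2 .$$

By (4), also $\int|h|\,|u^2-\tilde u^2|=o(\|\tilde u\|_a^2)$. Therefore, uniformly in $u$,

$$\int hu^2-\mathcal E(u,u)-a\|u\|_2^2=\int h\tilde u^2-(1+o(1))\|\tilde u\|_a^2.\tag{5}$$

The left side is the quadratic form of $\mathcal H_B(\xi_0+h)-a$.

Now take any sequence along which $a\to\infty$, $\|h\|_2\le(1+o(1))r$ and $\Lambda_1(\xi_0+h)\ge(1-o(1))a$. Apply (5) to $u=\varphi$. Since $\|\tilde u\|_a^2\ge(1-o(1))a$, we obtain

$$(1-o(1))\|\tilde u\|_a^2\le\int h\tilde u^2\le\|h\|_2\|\tilde u\|_4^2\le\frac{\|h\|_2}{r}\|\tilde u\|_a^2.\tag{6}$$

Thus $\|h\|_2\sim r$, and all the inequalities in (6) are asymptotic equalities.

The last one says that the rescaled functions $\tilde u$ form an optimizing sequence for the Sobolev inequality. As $\|\tilde u\|_2\to1$, Lemma A.2 provides points $y$ such that, up to sign,

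$$a^{-d/4}\tilde u(y+\cdot/\sqrt a)\to\psi\quad\text{in }H^1(\mathbb R^d).$$

The convergence then holds in $L^2\cap L^4$, and there it also holds with $\varphi$ in place of $\tilde u$. Since $\psi>0$ and $\varphi$ vanishes outside $B$, eventually $y\in B$. Asymptotic equality in the Cauchy–Schwarz step of (6) gives $\|h-V_{a,y}\|_2=o(r)$.

If $u$ is any function in the form domain with $\tilde u\perp\psi_{a,y}$, then (4) and Lemma A.2 bound the right side of (5) by $(-2\gamma+o(1))\|\tilde u\|_a^2$. These functions form a subspace of codimension one, so $\Lambda_2\le(1-\gamma)a$ eventually.

Hence (3) holds eventually along every such sequence. It follows that for some $\kappa\in(0,\gamma)$ and all large $a$, the conditions

$$\xi_0\in\mathcal K_a,\qquad\|h\|_2\le(1+\kappa)r,\qquad\Lambda_1(\xi_0+h)>(1-\kappa)a$$

imply (3). The isoperimetric inequality (14) now proves (b).

For (a), fix $\tau\in(0,1)$. By (6), for large $a$ we have $\Lambda_1(\xi_0+h)\le a$ whenever $\xi_0\in\mathcal K$ and $\|h\|_2\le(1-\tau)r$. So (14) gives $T_R(a)\le\overline\Phi((1-\tau)r)$.

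Conversely, take $h=(1+\tau)V_{a,y}$ with $y$ the center of $B$, and let $\tilde u$ be $\psi_{a,y}$ times a fixed cutoff. The right side of (5) is then $(\tau+o(1))\|\tilde u\|_a^2>0$. Thus $\Lambda_1>a$ on $\mathcal K+h$, and (15) gives $T_R(a)\ge\overline\Phi((1+\tau)r)$. ∎

We now resample the cell averages of the noise. With an independent copy $\xi'$ of $\xi$, put

$$\xi^*=\xi+g,\qquad g=(\cos(1/r)-1)P\xi+\sin(1/r)P\xi'.$$

This is an Ornstein–Uhlenbeck step for $P\xi$ that leaves the independent part $\xi-P\xi$ unchanged. Hence $(\xi,\xi^*)$ is an exchangeable pair of white noises, as in Stein's method [26]. Define

$$X=\frac{\Lambda_1(\xi)-a}{s},\qquad X^*=\frac{\Lambda_1(\xi^*)-a}{s}.$$

The following is the analogue of the decomposition in [10].

**Corollary 3.3.** *Let $M>0$ and $\eta\in(0,1/10)$. For large $a$, if $\xi$ is $(\eta,a)$-regular and $|X|\le M$, then*

$$X^*=X+\phi Z-\tfrac12+\delta.$$

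*Here $Z$ is standard normal conditionally on $\xi$, the factor $\phi$ is a function of $\xi$, and*

$$|\phi-1|\le3\eta,\qquad\mathbb P(|\delta|>C\eta\mid\xi)\le\eta,$$

*with an absolute constant $C$.*

*Proof.* Write $\xi=\xi_0+h$ as in (3). The Cauchy–Schwarz inequality on each cell gives $\|Ph\|_\infty\le Ca^{11d/40}r$, with $C$ depending on $R$. Suppose that $\xi'$ satisfies (2), which has probability tending to one. Then

$$\|g\|_\infty=O\big(r^{-1}a^{d/4+1/10}\big)=O\big(sa^{1/10}\big)=o(a).$$

The spectral gap $\Gamma=\Lambda_1-\Lambda_2$ is at least $\gamma a/2$, and $\mathcal H_B(\xi^*)=\mathcal H_B(\xi)+g$. Splitting a trial function into its components along and orthogonal to $\varphi$ gives

$$0\le\Lambda_1(\xi^*)-\Lambda_1(\xi)-\int g\varphi^2\le\frac{\|g\|_\infty^2}{\Gamma-2\|g\|_\infty}=O\big(s^2a^{-4/5}\big)=o(s),\tag{7}$$

because $s=O(\sqrt a)$. The linear term is

$$\int g\varphi^2=\sin(1/r)\langle\xi',P\varphi^2\rangle+(\cos(1/r)-1)\langle P\xi,\varphi^2\rangle.\tag{8}$$

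The cells have side $o(a^{-1/2})$. So averaging $\psi_{a,y}^2$ over the grid, extended to $\mathbb R^d$, changes it by $o(sr)$ in $L^2$. Together with (3), this yields

$$\|P\varphi^2-sV_{a,y}\|_2\le2\eta sr.$$

Thus the first term in (8) equals $s\phi Z$, where $\phi=\sin(1/r)\|P\varphi^2\|_2/s$ satisfies $|\phi-1|\le3\eta$. Moreover,

$$\langle P\xi,\varphi^2\rangle=\langle h,P\varphi^2\rangle+O(a^{d/4+1/10})=sr^2(1+O(\eta)),$$

since $sr^2\asymp a$ and $d/4+1/10<1$. The second term in (8) is therefore $s(-1/2+O(\eta))$. The claim follows from (7). ∎

*Proof of Lemma 3.1.* We first change the level and then the size of the cube.

*Step 1.* Fix $x\in\mathbb R$ and a small $\tau>0$, and take $\eta=\tau^2$. Let

$$p(z,z')=(2\pi)^{-1/2}\exp\big(-(z'-z+\tfrac12)^2/2\big).$$

Under the conditions of Corollary 3.3, every interval $J$ satisfies

$$\mathbb P(X^*\in J\mid\xi)=\int_Jp(X,z')\,dz'+O(\eta).$$

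Let $I=(0,\tau]$ and $J=(x,x+\tau']$, where $|\tau'-\tau|\le\tau^2$. Since $s=o(a)$, Lemma 3.2(b) applies on $\{X\in I\cup J\}$. For large $a$ we get

$$\mathbb P(X\in I,X^*\in J)=\tau p(0,x)(1+O(\tau))\,\mathbb P(X\in I)+O(\beta_a),$$

$$\mathbb P(X\in J,X^*\in I)=\tau p(x,0)(1+O(\tau))\,\mathbb P(X\in J)+O(\beta_a),$$

with constants depending only on $x$. The left sides are equal by exchangeability, and $p(0,x)/p(x,0)=e^{-x}$. Hence

$$\mathbb P(X\in J)=e^{-x}(1+O(\tau))\,\mathbb P(X\in I)+O(\beta_a/\tau).\tag{9}$$

Define $b_0=a$, $b_{j+1}=b_j+\tau s(b_j)$ and $\Theta(b)=b+xs(b)$. The intervals $(b_j,b_{j+1}]$ partition $(a,\infty)$. Since $\Theta'(b)\to1$ as $b\to\infty$, their images under $\Theta$ partition $(\Theta(a),\infty)$ when $a$ is large. After normalization at level $b_j$, the $j$th interval and its image have the form $I$ and $J$.

Apply (9) at each level $b_j$ and sum over $j$:

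$$T_R(a+xs(a))=e^{-x}(1+O(\tau))T_R(a)+O\Big(\tau^{-1}\sum_{j\ge0}\beta_{b_j}\Big).$$

By (1), $\rho b_j^{2-d/2}$ increases by at least $\tau/2$ at each step. So the last sum is $O(\beta_a/\tau)$, which is $o(T_R(a))$ by Lemma 3.2(a). Letting $a\to\infty$ and then $\tau\to0$ proves

$$T_R(a+xs(a))\sim e^{-x}T_R(a).\tag{10}$$

*Step 2.* We claim that for $0<\ell<R$,

$$(R/\ell-1)^d\le\liminf_{a\to\infty}\frac{T_R(a)}{T_\ell(a)}\le\limsup_{a\to\infty}\frac{T_R(a)}{T_\ell(a)}\le(R/\ell+1)^d.\tag{11}$$

The cube $D_R$ contains at least $(R/\ell-1)^d$ cubes of side $\ell$ with disjoint closures. Their principal eigenvalues are independent and at most $\Lambda_1(D_R)$. This gives the lower bound.

For the upper bound, cover $\overline{D}_R$ by at most $(R/\ell+1)^d$ cubes of side $\ell$. Choose $\lambda>0$ such that each ball of radius $\lambda$ centered in $\overline{D}_R$ lies in one of them.

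Suppose that $\xi$ is $(\eta,a)$-regular in $D_R$, with center $y$. Let $\chi$ be a cutoff supported in the ball of radius $\lambda$ about $y$, equal to one on the ball of radius $\lambda/2$, with $|\nabla\chi|\le C/\lambda$. For large $a$, the mass of $\varphi^2$ outside the smaller ball is at most $2\eta^2$.

By (13), the trial function $\chi\varphi$ shows that one of the covering cubes has principal eigenvalue at least $\Lambda_1(D_R)-C\eta^2\lambda^{-2}$. Since $d\ge2$, the function $s(a)$ is bounded below for $a\geq 1$. Therefore

$$T_R(a)\le(R/\ell+1)^d\,T_\ell\big(a-C'\eta^2\lambda^{-2}s(a)\big)+\beta_a .$$

Using (10) and $\beta_a=o(T_R(a))$, and then letting $\eta\to0$, we obtain (11).

Finally, apply (11) to both $R$ and $1$, and let $\ell\to0$. This gives $T_R(a)\sim R^dT_1(a)$, which together with (10) proves the lemma. ∎

*Proof of Theorem 2.1.* Write $a=a_L$ and $s=s_L$. For every $\tau>0$ we have $T_1(a)\le L^{-d}\le T_1(a-\tau s)$. Lemmas 3.1 and 3.2 therefore give

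$$L^dT_R(a+xs)\to R^de^{-x},\qquad L^d\beta_a\to0.\tag{12}$$

As in [9, 15], we compare $D_L$ with smaller cubes. Fix $m\ge2$ and tile $\mathbb R^d$ by cubes of side $m^2$. Let $B_i^-$ and $B_i^+$ be the cubes of sides $m^2-m$ and $m^2+m$ concentric with the tiles. Keep the inner cubes $B_i^-$ contained in $D_L$ and the outer cubes $B_i^+$ that meet $D_L$. Each family has $(1+o(1))(L/m^2)^d$ members.

There are Lipschitz functions $\chi_i$, vanishing outside $B_i^+$, such that $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le Cm^{-2}$ on $D_L$. Choose $C'$ with $C\le C's$ for all large $L$, and put

$$\mathcal N^-(x)=\#\{i:\Lambda_1(B_i^-)>a+xs\},$$

$$\mathcal N^+(x)=\#\{i:\Lambda_1(B_i^+)>a+(x-C'm^{-2})s\}.$$

Always $\mathcal N^-(x)\le\mathcal N^+(x)$. By Lemma 3.2(b) and (12), with probability tending to one no outer cube has two eigenvalues above $a+(x-C'm^{-2})s$. On that event Lemma A.1(d) gives

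$$\mathcal N^-(x)\le\mathcal N_{D_L}(a+xs)\le\mathcal N^+(x).$$

By (12),

$$\mathbb E\,\mathcal N^-(x)\to(1-1/m)^de^{-x},\qquad\mathbb E\,\mathcal N^+(x)\to(1+1/m)^de^{-x+C'/m^2}.$$

Markov's inequality for $\mathcal N^+-\mathcal N^-$ now yields

$$\limsup_{L\to\infty}\mathbb P\big(\mathcal N_{D_L}(a+xs)\ne\mathcal N^-(x)\big)\le C_x/m .$$

Let $\mu_1\ge\mu_2\ge\cdots$ be the ordered values of $(\Lambda_1(B_i^-)-a)/s$, and let $z_k$ be the center of the cube that gives $\mu_k$. The inner cubes carry independent, identically distributed eigenvalues. By (12), the points $(\mu_k,z_k/L)$ converge to a Poisson process on $(-\infty,\infty]\times[0,1]^d$ with intensity $(1-1/m)^de^{-x}dx\,dz$.

From now on, $o_P(1)$ denotes a quantity that tends to zero in probability when first $L\to\infty$ and then $m\to\infty$. Apply the preceding probability bound at the points $x$ of a fine finite grid. Since $\mu_k$ is tight, we get

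$$X_{k,L}-\mu_k=o_P(1)\qquad\text{for every }k.$$

The limiting intensity tends to $e^{-x}dx\,dz$ as $m\to\infty$, so the theorem follows. ∎

*Proof of Theorem 2.2.* We keep the notation of the previous proof. Let $\varphi^{(j)}$ be the principal eigenfunction of the inner cube that gives $\mu_j$. These functions are orthonormal and belong to the form domain of $\mathcal H_{D_L}$.

Fix $k$ and put $q_l=\sum_{j\le k}\langle\varphi^{(j)},\varphi_{l,L}\rangle^2$. Then

$$0\le q_l\le1,\qquad\sum_lq_l=k,\qquad\sum_lq_lX_{l,L}=\sum_{j\le k}\mu_j.$$

Consequently,

$$(X_{k,L}-X_{k+1,L})\sum_{l\le k}(1-q_l)\le\sum_{j\le k}(X_{j,L}-\mu_j)=o_P(1).$$

By Theorem 2.1 the first factor converges in law to a positive variable. Hence the orthogonal projections onto the spans of $(\varphi^{(j)})_{j\le k}$ and $(\varphi_{j,L})_{j\le k}$ differ by $o_P(1)$. Comparing the statements for $k$ and $k-1$ gives, for a suitable sign,

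$$\|\varphi_{k,L}\mp\varphi^{(k)}\|_2=o_P(1).$$

By Lemma 3.2(b), (12) and a union bound, with probability tending to one the noise is $(1/m,a)$-regular in the $k$th cube. Let $y_k$ and $\xi=\xi_0+h$ be as in (3). Then

$$a^{-d/4}\varphi_{k,L}(y_k+\cdot/\sqrt a)=\pm\psi+o_P(1)\quad\text{in }L^2.$$

The equicontinuity in Lemma A.3 makes this approximation uniform. The function $\psi$ is continuous, vanishes at infinity and has a unique maximum at the origin. So the sign is positive and

$$\sqrt a\,|U_{k,L}-y_k|=o_P(1).$$

This proves statement 2. It also gives $(U_{k,L}-z_k)/L=o_P(1)$, which proves statement 1.

Finally, (3) gives $\|a^{-1}h(y_k+\cdot/\sqrt a)-Q^2\|_2\le\|Q^2\|_2/m$. For $f\in C_c^\infty(\mathbb R^d)$, the Hölder–Besov bound on $\xi_0$ gives

$$a^{d/2-1}\big\langle\xi_0,f(\sqrt a(\cdot-U_{k,L}))\big\rangle=O(a^{d/4-7/8})=o(1).$$

Adding the two contributions proves statement 3. ∎

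*Proof of Corollary 2.3.* Let $B$ be a cube of side $R$, and let $\xi=\xi_0+h$ with $\xi_0\in\mathcal K$. By the Gagliardo–Nirenberg inequality, the form of $-\mathcal H_B(\xi)$ at $e^Wv$ is at least

$$c\|\nabla v\|_2^2-C(1+\|h\|_2)^{4/(4-d)}\|v\|_2^2.$$

Counting Dirichlet eigenvalues of the Laplacian gives $\mathcal N_B(0)\le C(1+\|h\|_2)^{2d/(4-d)}$. By (14), $\mathcal N_B(0)$ therefore has all moments.

Since $\mathbb P(\Lambda_2(B)>a)\le\beta_a$, Hölder's inequality yields $\mathbb E\,\mathcal N_B(a)\sim T_R(a)$. Lemma A.1(d), applied with unit cubes and with the outer cubes above, gives

$$T_1(a)\le N(a)\le m^{-2d}\,\mathbb E\,\mathcal N_{D_{m^2+m}}(a-Cm^{-2}).$$

Now use Lemma 3.1 and let $m\to\infty$. ∎

## 4. Conclusion and further work

We have shown that the edge of the spectrum of the white noise Anderson Hamiltonian has Poisson statistics in dimensions two and three, with the eigenfunction and noise profiles conjectured in [15]. Renormalization enters only through Lemma A.1, so the argument should extend to other singular Gaussian potentials.

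The centering $a_L$ is defined through a tail probability, and we have not expanded it beyond first order. Doing so to the precision $s_L$ amounts to finding the prefactor of the Lifshitz tail, predicted by Cardy [7] and by Brézin and Parisi [4].

Corollary 3.3 also suggests that, when the whole noise evolves as an Ornstein–Uhlenbeck process, the normalized principal eigenvalue converges to the Brown–Resnick process. We do not prove this here. Another natural question is whether Theorem 2.2 leads to localization of the parabolic Anderson model on a single island.

## Appendix

We use the following result of Matsuda and van Zuijlen [23]. The exponential transform behind it goes back to Hairer and Labbé [14]; see also Mouzard and Ouhabaz [25] for the torus.

*For every cube $B$ there are random smooth functions $W_\varepsilon:\bar B\to\mathbb R$ and $F_\varepsilon:\bar B\to\mathbb R^d$, converging uniformly in probability to continuous limits $W$ and $F$, such that*

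$$e^{2W_\varepsilon}\big(\xi_\varepsilon-c_\varepsilon+\Delta W_\varepsilon+|\nabla W_\varepsilon|^2\big)=\nabla\cdot F_\varepsilon .$$

In [23] the left side is shown to converge in a Hölder–Besov space of order greater than $-1$. The stated form follows by working on a larger cube, multiplying by a cutoff and applying $\nabla\Delta^{-1}$.

**Lemma A.1.** *(a) The operator $-\mathcal H_B$ is associated with the closed form*

$$\mathcal E(e^Wv,e^Ww)=\int_Be^{2W}\nabla v\cdot\nabla w+\int_BF\cdot\nabla(vw),\qquad v,w\in H_0^1(B).$$

*For a cube $B'\subset B$, the form of $-\mathcal H_{B'}$ is its restriction to $e^WH_0^1(B')$.*

*(b) There are a version of $\mathcal H_B$ and a set $\Omega_0$ of full measure such that $\mathcal H_B(\xi_0+h)=\mathcal H_B(\xi_0)+h$, as a form sum, for all $\xi_0\in\Omega_0$ and all $h\in L^2(\mathbb R^d)$.*

*(c) The law of the spectrum of $\mathcal H_B$ is invariant under translations of $B$. Cubes with disjoint closures give independent operators.*

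*(d) For Lipschitz $\chi$ and $u$ in the form domain,*

$$\mathcal E(\chi u,\chi u)=\mathcal E(u,\chi^2u)+\int|\nabla\chi|^2u^2.\tag{13}$$

*If the cubes $B_i\subset B$ are disjoint, then $\mathcal N_B(a)\ge\sum_i\mathcal N_{B_i}(a)$. If instead $\chi_i$ vanishes outside a cube $B_i$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le\theta$ on $B$, then $\mathcal N_B(a)\le\sum_i\mathcal N_{B_i}(a-\theta)$.*

*Proof.* Integration by parts shows that the mollified forms are given by the formula in (a), with $W_\varepsilon,F_\varepsilon$ in place of $W,F$. Fix a sequence $\varepsilon_n\to0$ along which these functions converge uniformly on a set $\Omega_0$ of full measure. Define $\mathcal H_B$ as the norm resolvent limit along this sequence whenever it exists.

For $\xi_0\in\Omega_0$ and $h\in L^2$, replacing $\xi_0$ by $\xi_0+h$ adds the term $-\int e^{2W_\varepsilon}h_\varepsilon vw$. Since $H_0^1(B)$ embeds compactly in $L^4(B)$, the resulting forms converge in norm on $H_0^1(B)$. They are uniformly coercive after adding a large multiple of $\int e^{2W_\varepsilon}vw$. Thus the resolvents converge in norm, on $B$ and on each $B'\subset B$. This proves (a) and (b).

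Statement (c) is inherited from the mollified operators. Identity (13) follows from the formula in (a). The first counting inequality is the min-max principle. For the second, work in a cube containing $B$ and all the $B_i$. Summing (13) gives

$$\sum_i\mathcal E(\chi_iu,\chi_iu)\le\mathcal E(u,u)+\theta\|u\|_2^2,$$

and the min-max principle applies through the isometry $u\mapsto(\chi_iu)_i$. ∎

**Lemma A.2.** *(a) Every real $w\in H^1(\mathbb R^d)$ satisfies*

$$\|Q\|_4^2\|w\|_4^2\le\|w\|_{H^1}^2=\|\nabla w\|_2^2+\|w\|_2^2.$$

*After translations and changes of sign, every optimizing sequence with unit $H^1$ norm converges in $H^1$ to $Q/\|Q\|_{H^1}$. Moreover, there is $\gamma\in(0,1/2)$ such that $\int Q^2w^2\le(1-2\gamma)\|w\|_{H^1}^2$ whenever $w\perp Q$ in $L^2$.*

*(b) Realize $\xi$ in a separable Hilbert space of distributions, and let $\overline\Phi$ be the standard normal tail. If $\mathcal K$ is compact and $\mathbb P(\xi\in\mathcal K)\ge1/2$, then for $t\ge0$ and $h\in L^2$,*

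$$\mathbb P\big(\xi\notin\mathcal K+\{f:\|f\|_2\le t\}\big)\le\overline\Phi(t)\le e^{-t^2/2},\tag{14}$$

$$\mathbb P(\xi\in\mathcal K+h)\ge\overline\Phi(\|h\|_2).\tag{15}$$

*Proof.* Optimizing sequences are compact up to translation by Lions [21]. An optimizer is a multiple of a positive solution of $\Delta Q+Q^3=Q$. Such a solution is radial and strictly decreasing about some point [12], and it is unique up to translation [17].

The operator $\Delta+Q^2$ has essential spectrum $(-\infty,0]$ and the positive eigenfunction $Q$. So $1$ is its simple, isolated top eigenvalue. For $w\perp Q$, the quantity $\|w\|_{H^1}^2-\int Q^2w^2$ is thus at least $c\|w\|_2^2$. It is also at least $\|w\|_{H^1}^2-\|Q\|_\infty^2\|w\|_2^2$. A convex combination of the two bounds gives $\gamma$.

Inequality (14) is the Gaussian isoperimetric inequality [3, 20]. Inequality (15) follows from the Cameron–Martin formula and the Neyman–Pearson lemma. ∎

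**Lemma A.3.** *Fix $k$. There is a deterministic modulus of continuity which, with probability tending to one as $L\to\infty$, is a modulus for $a_L^{-d/4}\varphi_{k,L}(\cdot/\sqrt{a_L})$ on $\mathbb R^d$.*

*Proof.* Put $a=a_L$. Choose $O(L^d)$ unit cubes in $D_L$ such that, for every $x\in D_L$, the part of $D_L$ within distance $1/10$ of $x$ lies in one of them.

We have $L^d=\exp((1/2+o(1))r^2)$. So (14) shows that, with probability tending to one, each of these cubes admits a decomposition $\xi=\xi_0+h$, with $\xi_0$ in the corresponding translate of $\mathcal K$ and $\|h\|_2\le2r$. By Theorem 2.1 we may also assume $|\Lambda_k(D_L)|\le2a$.

Fix $x\in D_L$ and its cube, and let $W,F$ be the functions of $\xi_0$ on that cube. Multiplying $\varphi_{k,L}$ by a cutoff near $x$ gives an element of the form domain of the cube. By Lemma A.1 and the locality of the form, $v=e^{-W}\varphi_{k,L}$ is a weak solution of

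$$\nabla\cdot(e^{2W}\nabla v+Fv)-F\cdot\nabla v+e^{2W}\big(h-\Lambda_k(D_L)\big)v=0$$

in the part of $D_L$ within distance $1/20$ of $x$. It has zero boundary values on $\partial D_L$.

Dilate space by $\sqrt a$ and multiply $v$ by $a^{-d/4}$. The resulting equation is uniformly elliptic with bounded first-order coefficients. Its zeroth-order coefficient is bounded in $L^2$ on unit balls, and $2>d/2$. The solution is bounded in $L^2$.

The De Giorgi–Nash estimates, in the interior and at the boundary [19, Chapter III, §§13–14], now bound the solution in a Hölder norm on the unit ball about $\sqrt a\,x$, uniformly in $x$ and $L$. The functions $W$ are uniformly bounded and equicontinuous, so multiplying by $e^W$ proves the claim. ∎
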